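\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amssymb}
\title[An effective Ratner theorem and biorthogonal frames]{An effective Ratner theorem in $\mathrm{SL}(n,\mathbb R)$ and uniform distribution of biorthogonal frames}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{col}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\begin{abstract}
We prove Ratner's equidistribution theorem, with a polynomial error term, for a family of non-horospherical unipotent subgroups of $\SL(n,\R)$, $n\ge5$. These are the subgroups that contain an $(n-l-1)$-dimensional group of transvections with a common fixed hyperplane. For the lattice $\SL(n,\Z)$ we require $l\le n/5$. For cocompact lattices arising from division algebras we require $l\le (n-2)/3$, and the estimate is uniform over all orbits. As a consequence, we obtain an asymptotic formula with an error term for every dense orbit of these lattices on the space of biorthogonal $l$-frames.
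\end{abstract}

\maketitle

\section{Introduction}

Let $G=\SL(n,\R)$, and let $\Gamma$ be a lattice in $G$. An $l$-frame is an $n\times l$ matrix $v$ of rank $l$. We write $\Vol(v)$ for the $l$-dimensional volume that it spans, and $\|\cdot\|$ for the Euclidean norm on matrices. The orbits of $\Gamma$ on frames are described by the following result.

\begin{thm}[Dani, Raghavan \cite{dr}; Veech \cite{ve}; Gorodnik \cite{go}]
Let $v$ be an $l$-frame, $1\le l<n$. The orbit $\Gamma v$ is dense if $\Gamma$ is cocompact. For $\Gamma=\SL(n,\Z)$, it is dense exactly when the span of $v$ contains no nonzero rational vector. Every dense orbit, ordered by $\|\gamma\|$, is uniformly distributed with respect to $dv/\Vol(v)$.
\end{thm}

Gorodnik and Weiss \cite{gw} extended the last statement to a large class of spaces $G/H$. Their proof rests on Ratner's theorems \cite{ra} and gives no error term. Error terms are known for almost every orbit \cite{gn}. For an individual orbit one can use mixing when $H$ contains a horospherical subgroup, as the stabilizer of a frame does; see \cite{mw} for the plane. Otherwise one needs an effective form of Ratner's equidistribution theorem. We prove such a theorem here.

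The space that we have in mind consists of the \emph{biorthogonal frames}:
$$
\mathcal Y_{n,l}=\{(v,\varphi)\in M_{n\times l}(\R)\times M_{l\times n}(\R):\ \varphi v=I_l\},\qquad g\cdot(v,\varphi)=(gv,\varphi g^{-1}).
$$
Throughout the paper $l\ge1$ and
$$
k=n-l,\qquad d=n-l-1.
$$
The stabilizer of the standard point $p_*\in\mathcal Y_{n,l}$ is $H=\diag(I_l,\SL(k,\R))$, and $\mathcal Y_{n,l}=G/H$ carries an invariant measure $dp$. The group $H$ contains no nontrivial horospherical subgroup of $G$. We always assume one of the following:
\begin{enumerate}
\item[(A)] $\Gamma=\SL(n,\Z)$ and $n\ge 5l$.
\item[(B)] $\Gamma$ is the group of elements of reduced norm one in an order of a central division algebra of degree $n$ over $\mathbb Q$ that splits over $\R$, and $n\ge 3l+2$.
\end{enumerate}
In case (B) the lattice is cocompact.

For $\Omega\subseteq\mathcal Y_{n,l}$ and $p^0=(v^0,\varphi^0)\in\mathcal Y_{n,l}$, let
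$$
N_T(\Omega,p^0)=|\{\gamma\in\Gamma:\ \|\gamma\|<T,\ \gamma\cdot p^0\in\Omega\}|.
$$
In case (A) put
$$
Q_T(p^0)=\min_{L}\ \min_{q\in\Z^n\setminus\{0\}}\max\{|q|,\ T\dist(q,L)\},
$$
where $L$ is either the column span of $v^0$ or the row span of $\varphi^0$. In case (B) put $Q_T(p^0)=T$. In both cases $1\le Q_T\le T$ for $T\ge 1$. We give $\mathcal Y_{n,l}$ the Riemannian metric induced from the ambient Euclidean space. A Borel set is called \emph{$M$-regular} if, for all $\rho\in(0,1)$, the $\rho$-neighborhood of its boundary has measure at most $M\rho$.

\begin{thm}\label{th_count}
Assume {\rm(A)} or {\rm(B)}. There are $c,\kappa>0$ such that for every compact $\mathcal C\subseteq\mathcal Y_{n,l}$, every $p^0\in\mathcal C$, every $M$-regular $\Omega\subseteq\mathcal C$ and every $T\ge1$,
$$
N_T(\Omega,p^0)=\left(\frac{c}{\Vol(v^0)^{d}}\int_\Omega\frac{dp}{\Vol(\varphi)^{d}}+O_{\mathcal C,M}\big(Q_T(p^0)^{-\kappa}\big)\right)T^{kd}.
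$$
\end{thm}

The main term is a special case of \cite{gw}; the error term is new. In case (A), $Q_T(p^0)\to\infty$ unless one of the two spans contains a nonzero rational vector, and then the orbit is not dense. So the theorem covers every dense orbit.

If the orbit is dense and $p^0$ has algebraic entries, Liouville's inequality bounds $Q_T(p^0)$ below by a power of $T$. Taking also a small ball for $\Omega$, we get:

\begin{col}
In case {\rm(B)} let $p^0$ be arbitrary. In case {\rm(A)} let $p^0$ have algebraic entries, with no nonzero rational vector in either span. Then the error term in Theorem \ref{th_count} is $O(T^{kd-\kappa'})$ for some $\kappa'>0$. For some $\kappa''>0$ and all large $T$, the points $\gamma\cdot p^0$ with $\|\gamma\|<T$ come within $T^{-\kappa''}$ of every point of a given compact set.
\end{col}

We now state the main result. Let $X=G/\Gamma$, with the invariant probability measure $\mu$ and the metric induced by a right invariant Riemannian metric on $G$. Let $\|f\|_{\Lip}$ be the sum of the supremum norm and the Lipschitz constant of $f$. Write $\R^{n-1}=\R^l\oplus\R^d$ and
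$$
u(b)=\begin{pmatrix}I_{n-1}&b\\0&1\end{pmatrix}\quad(b\in\R^{n-1}),\qquad U=\{u(b):\ b\in\R^d\}.
$$
Thus $U$ has codimension $l$ in a horospherical subgroup.

Let $R\ge1$, and let $\Theta:\R^N\to G$ be a polynomial map, possibly constant. Denote by $\nu=\nu_{R,\Theta}$ the image of the uniform probability measure on $[-R,R]^d\times[0,1]^N$ under the map $(b,t)\mapsto u(b)\Theta(t)\Gamma$. In case (A) put
$$
D(\nu)=\min\Big\{R,\ \min_w\max_{b,t}\|u(b)\Theta(t)w\|\Big\},
$$
where $w$ runs over the nonzero vectors $q_1\wedge\dots\wedge q_j$ with $q_i\in\Z^n$ and $0<j<n$. In case (B) put $D(\nu)=R$.

\begin{thm}\label{th_erg}
Assume {\rm(A)} or {\rm(B)}. For every bounded Lipschitz function $f$ on $X$,
$$
\left|\int_X f\,d\nu-\int_X f\,d\mu\right|\ll D(\nu)^{-\kappa}\|f\|_{\Lip}.
$$
The exponent $\kappa>0$ and the implied constant depend only on $\Gamma$, $N$ and the degree of $\Theta$.
\end{thm}

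\begin{example}
Let $W$ be a connected unipotent subgroup containing $U$. Up to conjugation, this includes every connected subgroup of codimension at most $l$ in a maximal unipotent subgroup. In suitable Malcev coordinates $u(b)\exp(t_1Z_1)\cdots\exp(t_NZ_N)$, the Haar measure of $W$ is $db\,dt$. So Theorem \ref{th_erg} applies to growing boxes in any orbit $Wx$, and it is an effective form of the theorem of Shah \cite{sh} for these groups.

In case (A), $D(\nu)\to\infty$ unless $W$ preserves a proper nonzero rational subspace of the lattice $x$, and then the orbit is not dense. In case (B), the action of $U$ is uniquely ergodic with a polynomial rate.
\end{example}

Polynomial rates for non-horospherical unipotent groups were obtained for spaces of affine lattices by Str\"ombergsson \cite{st} and Kim \cite{ki}. For groups of rank two and products of copies of $\SL_2$ they are due to Lindenstrauss, Mohammadi, Wang and Yang \cite{lmw,ya,lmwy,lmy}; see also Xing \cite{xi}. In arbitrary dimension, the closest result known to us is that of Lin \cite{li}, for horospherical subgroups of a semisimple subgroup whose Lie algebra has an irreducible complement. Our $U$ is horospherical in $H$, but $H$ has a noncompact centralizer, and the complement of its Lie algebra has $2l$ nontrivial and $l^2$ trivial summands.

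\begin{remark}
Some linear restriction on $l$ is needed. If $n$ is even and $l\ge n/2$, then $U$ lies in $\SL(n/2,\R)^2$. Real quadratic fields give closed orbits of this group in the space of lattices, and a typical $U$-orbit inside such an orbit has $D(\nu)\to\infty$ without being dense in $X$. We do not reach the whole range $l<n/2$, and we do not treat other lattices.
\end{remark}

The proof of Theorem \ref{th_erg} has no iterative step that improves dimension. Locally, an average over $U$ is the integral of a fixed function on $\R^{n-1}$ over an affine plane of codimension $l$. By Fourier analysis, such integrals are small on average provided that the planes lie in any given slab of width $\delta$ with probability at most $\delta^{l+1/2}$. We obtain this bound directly from the fact that $\Gamma$ lies in an \emph{additive} lattice of matrices.

Section \ref{sec_lim} reduces Theorem \ref{th_count} to an estimate for averages over balls in $H$. Section \ref{sec_ud} deduces that estimate from Theorem \ref{th_erg}, which is proved in Section \ref{sec_erg}. A bound for excursions to infinity, needed only in case (A), is proved in the Appendix.

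\section{From averages to counting functions}\label{sec_lim}

Normalize the Haar measure $dg$ on $G$ so that it induces $\mu$, and the Haar measure $dh$ on $H$ so that $dg=dp\,dh$. For $h\in H$ let $\|h\|_H$ be the norm of its $k\times k$ block, and let $H_T=\{h\in H:\|h\|_H<T\}$.

The letter $C$ denotes constants that may change from line to line. Note that the function $x\mapsto f(gx)$ has Lipschitz norm $\ll\|g\|^C\|f\|_{\Lip}$.

\begin{pro}\label{p_ball}
There are $c,\kappa>0$ such that, uniformly for $g_0$ in a compact subset of $G$ and $T\ge1$,
$$
T^{-kd}\int_{H_T}f(hg_0^{-1}\Gamma)\,dh=c\int_Xf\,d\mu+O\big(Q_T(g_0p_*)^{-\kappa}\|f\|_{\Lip}\big).
$$
\end{pro}

This is proved in the next section. We pass from it to counting by the duality argument of \cite{go,gw}.

\begin{proof}[Proof of Theorem \ref{th_count}]
We may assume that $T$ is large. For $p=(v,\varphi)$ in a compact set, choose a bounded Borel section $p\mapsto s_p\in G$ with $s_pp_*=p$. Put $g_0=s_{p^0}$. Let $\iota$ consist of the last $k$ columns of $s_p$, and $\pi$ of the last $k$ rows of $g_0^{-1}$. Identifying $h$ with its block, we have
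$$
s_phg_0^{-1}=v\varphi^0+\iota h\pi.
$$
By Jacobi's identity for complementary minors, $\Vol(\iota)=\Vol(\varphi)$ and $\Vol(\pi)=\Vol(v^0)$. The polar decompositions of $\iota$ and $\pi$ give bounded $h_1,h_2\in H$, independent of $h$, such that
$$
\|s_phg_0^{-1}\|=\big(\Vol(\varphi)\Vol(v^0)\big)^{1/k}\|h_1hh_2\|_H+O(1).
$$
The quantity $Q_T=Q_T(p^0)$ changes by a bounded factor when $T$ does. Hence Proposition \ref{p_ball}, applied with $g_0h_2$ in place of $g_0$, gives for $f\ge0$
\begin{equation}\label{eq_skew}
T^{-kd}\int_{\|s_phg_0^{-1}\|<T}f(s_phg_0^{-1}\Gamma)\,dh
=\frac{c\int f\,d\mu}{\Vol(\varphi)^d\Vol(v^0)^d}+O\big(Q_T^{-\kappa}\|f\|_{\Lip}\big).
\end{equation}

Let $\rho$ be small. Take $\chi\ge0$ supported in the $\rho$-neighborhood of the identity, with $\int\chi\,dg=1$, such that $f(g\Gamma)=\sum_\gamma\chi(g\gamma)$ has $\|f\|_{\Lip}\ll\rho^{-C}$. Put $\mathcal B(\Omega,T)=\{g:\|g\|<T,\ g\cdot p^0\in\Omega\}$. Let $\Omega^+$ and $\Omega^-$ be obtained from $\Omega$ by adding and removing the $C\rho$-neighborhood of $\partial\Omega$. Since
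$$
\int_{\mathcal B}f(g\Gamma)\,dg=\sum_{\gamma\in\Gamma}\int_G\chi(g)1_{\mathcal B}(g\gamma)\,dg
$$
for every Borel set $\mathcal B$, the number $N_T(\Omega,p^0)$ lies between the integrals of $f(g\Gamma)$ over the two sets $\mathcal B(\Omega^\pm,(1\pm C\rho)T)$.

Write $g=s_phg_0^{-1}$ and apply \eqref{eq_skew} for each $p\in\Omega^\pm$. Both integrals equal the asserted main term up to $O(T^{kd}(\rho+\rho^{-C}Q_T^{-\kappa}))$. It remains to take for $\rho$ a small constant times a small negative power of $Q_T$.
\end{proof}

\section{Uniform distribution of balls in $H$}\label{sec_ud}

\subsection{Exterior powers}
Write $\R^n=\R^l\oplus\R^k$ and $\R^k=\R^d\oplus\R e_n$. A decomposable vector $w\in\bigwedge^j\R^n$, $0<j<n$, can be written as
$$
w=\sum_{I\subseteq\{1,\dots,l\}}e_I\wedge v_I,\qquad v_I\in{\textstyle\bigwedge^{j-|I|}}\R^k.
$$
Each $v_I$ is decomposable, the terms are orthogonal, and $H$ acts on each $v_I$ separately. Let $w^0$ be the sum of the terms in which $v_I$ has degree $0$ or $k$, and let $w'=w-w^0$. Then $H$ fixes $w^0$. Since $l<k$, there are three possibilities:
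\begin{itemize}
\item $j\le l$ and $w^0\in\bigwedge^j\R^l$;
\item $j\ge k$ and $w^0\in\bigwedge^{j-k}\R^l\wedge\bigwedge^k\R^k$;
\item $l<j<k$ and $w^0=0$.
\end{itemize}

Put $a_T=\diag(I_l,TI_d,T^{-d})$, so that $a_Tu(b)a_T^{-1}=u(T^kb)$ for $b\in\R^d$. Let $v\in\bigwedge^i\R^k$ be decomposable, $0<i<k$. Write $v=v_0+v_1\wedge e_n$ with $v_0,v_1\in\bigwedge\R^d$. For $b\in\R^d$,
\begin{equation}\label{eq_au}
a_Tu(b)v=T^i(v_0+v_1\wedge b)+T^{i-k}v_1\wedge e_n,\qquad \|v_1\wedge b\|=\|v_1\|\,|Pb|,
\end{equation}
where $P$ is an orthogonal projection of $\R^d$ of rank $k-i\ge1$.

\subsection{Expanding translates}
Let $g_0$ lie in a compact set, $x=g_0^{-1}\Gamma$, and $Q_T=Q_T(g_0p_*)$.

\begin{lem}\label{l_exp}
Let $T\ge1$ and $1/T\le\rho\le1$. Let $B=b_1+[-\rho,\rho]^d$ with $b_1\in\R^d$, $|b_1|\le1/\rho$. Then
$$
\frac1{|B|}\int_Bf(a_Tu(b)x)\,db=\int_Xf\,d\mu+O\big((\rho^2Q_T)^{-\kappa}\|f\|_{\Lip}\big).
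$$
\end{lem}

\begin{proof}
The left side is $\int f\,d\nu$ for $R=T^k\rho$ and the constant map $\Theta=a_Tu(b_1)g_0^{-1}$. By Theorem \ref{th_erg} it suffices to show that $D(\nu)\gg\rho^2Q_T$. We have $R\ge\rho^2Q_T$, which settles case (B).

In case (A), let $w$ be a nonzero wedge of $j$ vectors of the lattice $x$, so that $\|w\|\gg1$. In \eqref{eq_au}, the maximum of $\|v_0+v_1\wedge b\|$ over $B$ is at least $\rho\|v_1\|$ and at least $\|v_0\|-\|v_1\|/\rho$. Therefore
$$
\max_{b\in B}\|a_Tu(b)w\|\gg\rho^2\big(\|w^0\|+T\|w'\|\big).
$$
We claim that $\|w^0\|+T\|w'\|\gg Q_T$. This is clear if $\|w'\|\ge\|w\|/2$. Otherwise $\|w^0\|\ge\|w\|/2$, so $j\le l$ or $j\ge k$.

Suppose that $j\le l$. Every unit vector in the subspace of $w$ is within $\|w'\|/\|w\|$ of $\R^l$. By Minkowski's theorem, this subspace contains a nonzero vector of $x$ of length $\ll\|w\|^{1/j}\ll\|w\|$. Its distance from $\R^l$ is $\ll\|w'\|$. Applying $g_0$, we get an integer vector which proves the claim.

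If $j\ge k$, the same argument applies to the annihilator of the subspace in the dual lattice, and to the row span of $\varphi^0$.
\end{proof}

\subsection{Iwasawa coordinates}
For $A\in\mathrm{GL}(n-1,\R)$ put $m(A)=\diag(A,1/\det A)$. We regard $\mathrm{GL}(d,\R)$ as a subgroup of $\mathrm{GL}(n-1,\R)$ acting trivially on $\R^l$.

\begin{proof}[Proof of Proposition \ref{p_ball}]
Every $h\in H$ has the form $o\,m(A)u(b)$ with $o\in\mathrm{SO}(k)$, $A\in\mathrm{GL}^+(d,\R)$ and $b\in\R^d$. The Haar measure is the image of a constant multiple of $\det A\,do\,dA\,db$, and
$$
\|h\|_H^2=\|A\|^2+|Ab|^2+(\det A)^{-2}.
$$
Substitute $A=TA_0$ and $b=A_0^{-1}b'$. The measure becomes $T^{kd}\,do\,dA_0\,db'$, and $H_T$ is given by
$$
\|A_0\|^2+|b'|^2<1-T^{-2k}(\det A_0)^{-2}.
$$
Let $1/T\le\rho\le1$. The part of the unit ball where $\det A_0<\rho$ has measure $\ll\rho^{1/d}$. Up to an error $O(\rho^{1/d}\|f\|_{\Lip})$, the left side in the proposition is therefore a constant multiple of
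$$
\int do\int_{\substack{\|A_0\|<1\\ \det A_0\ge\rho}}dA_0\int_{|b'|^2<1-\|A_0\|^2}f\big(o\,m(A_0)a_Tu(A_0^{-1}b')x\big)\,db'.
$$
Here $|A_0^{-1}b'|\le1/\rho$ and $\|m(A_0)\|\ll1/\rho$.

Adding $t\in[-\rho,\rho]^d$ to $A_0^{-1}b'$ shifts $b'$ by $O(\rho)$, so it changes the inner integral by $O(\rho\|f\|_{\Lip})$. We average over $t$ and apply Lemma \ref{l_exp} to the function $y\mapsto f(o\,m(A_0)y)$. The result is $c\int f\,d\mu$, with an error $O((\rho^{1/d}+\rho^{-C}Q_T^{-\kappa})\|f\|_{\Lip})$. Take for $\rho$ a small negative power of $Q_T$.
\end{proof}

\section{Ergodic theorem}\label{sec_erg}

In this section and in the Appendix, constants depend only on $\Gamma$, $N$ and $\deg\Theta$, unless stated otherwise.

\subsection{Mixing and non-divergence}
In case (A), let $X(\eps)$ be the set of lattices with no nonzero vector shorter than $\eps$. In case (B), let $X(\eps)=X$. Every point of $X(\eps)$ is of the form $g\Gamma$ with $\|g^{\pm1}\|\ll\eps^{-C}$. Put
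$$
z_r=\diag(r^{1/n}I_{n-1},r^{-(n-1)/n}),\qquad\text{so that}\quad z_ru(b)z_r^{-1}=u(rb).
$$
Let $[g]$ be the larger of the operator norms of $g$ and $g^{-1}$ on $\bigwedge\R^n$. Note that $[z_r]\le r$ for $r\ge1$.

We use two results of Kleinbock and Margulis.

\begin{enumerate}
\item[(I)] There is $\kappa_0\in(0,1)$ with the following property. Let $\int f\,d\mu=0$, $y\in X(\eps)$, $r\ge1$, and let $\chi$ be supported in the ball of radius $3$ in $\R^{n-1}$. Then
$$
\left|\int_{\R^{n-1}}f(z_ru(b)y)\chi(b)\,db\right|\ll\eps^{-C}r^{-\kappa_0}\|f\|_{\Lip}\|\chi\|_{\Lip}.
$$
\item[(II)] There is $\sigma>0$ such that $\nu\{y:gy\notin X(\eps)\}\ll\eps^\sigma$ whenever $[g]\le D(\nu)$ and $\eps>0$.
\end{enumerate}

Statement (I) is the effective equidistribution of expanding horospheres, \cite[Proposition 2.4.8]{km96} and \cite[Theorem 2.3]{km12}. It is stated there for smooth functions, and the form above follows by a partition of unity and smoothing. Statement (II) is \cite[Theorem 5.2]{km98} for polynomial maps. Its hypothesis holds because $\max_{b,t}\|gu(b)\Theta(t)w\|\ge1$ for every $w$.

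In case (A), for a lattice $y$ and $0\le j\le n$, let $\alpha_j(y)^{-1}$ be the least covolume of a subgroup of $y$ of rank $j$, with $\alpha_0=\alpha_n=1$. Let $\alpha=\max_j\alpha_j$. For $\rho\ge1$, the ball of radius $\rho$ about the origin contains $\ll\rho^n\alpha(y)$ points of $y$ \cite[Lemma 3.1]{emm}.

The exponent $\sigma$ in (II) is too small for our purposes. It is improved by the following proposition, which is proved in the Appendix.

\begin{pro}\label{p_tail}
In case {\rm(A)}, there is $\kappa_1>0$ such that for all $K>0$,
$$
\nu\{y:\alpha(y)\ge K\}\ll K^{-n/2}+D(\nu)^{-\kappa_1}.
$$
\end{pro}

\subsection{Returns to tubes}
Fix $\eps\in(0,1)$ and $\delta\in(0,1/20)$. Let $E$ be the space of row vectors in $\R^n$ that are supported on the first $l$ coordinates. For $y_0\in X$ and a row vector $\zeta$ with $1\le|\zeta|\le2$, define the \emph{tube}
$$
\mathcal T_\delta(y_0,\zeta)=\{gy_0:\ \|g^{\pm1}\|_{\mathrm{op}}\le2,\ \dist(\zeta g^{-1},E)\le3\delta\}.
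$$

For a nonzero row vector $\zeta$, let $s_\zeta\in G$ act as $\delta^{1/n}$ on $\ker\zeta$ and as $\delta^{1/n-1}$ on the orthogonal line. If $|\zeta|\asymp1$, then
\begin{equation}\label{eq_s}
|s_\zeta v|\asymp\delta^{1/n}\big(|v|+\delta^{-1}|\zeta v|\big).
\end{equation}
It follows that for $|\zeta|,|\eta|\asymp1$,
\begin{equation}\label{eq_ss}
\|g^{\pm1}\|\ll1\ \text{ and }\ |\zeta g^{-1}-\eta|\ll\delta\quad\Longrightarrow\quad\|(s_\eta g s_\zeta^{-1})^{\pm1}\|\ll1.
\end{equation}
Also $[s_\zeta]\le1/\delta$, and $s_\eta$ commutes with $U$ when $\eta\in E$.

In case (A), let $Y_\delta$ be the set of $y\in X$ such that
\begin{equation}\label{eq_Y}
z_{1/\delta}^{-1}y\in X(\eps)\quad\text{and}\quad\alpha(s_\eta y)^n\le\delta^{-(2l-3/2)}\ \text{ for all unit }\eta\in E.
\end{equation}
In case (B), let $Y_\delta=X$.

The next lemma is the arithmetic part of the proof. Orders in division algebras are used in a related way to separate lattice elements in \cite{sv}.

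\begin{lem}\label{l_tube}
If $R\ge1/\delta$, then every tube $\mathcal T=\mathcal T_\delta(y_0,\zeta)$ satisfies
$$
\nu_{R,\Theta}(\mathcal T\cap Y_\delta)\ll\eps^{-C}\delta^{l+1/2}.
$$
\end{lem}

\begin{proof}
Cover $[-R,R]^d$ by $O((R\delta)^d)$ cubes of side $1/\delta$. In each piece of an orbit that meets $\mathcal T\cap Y_\delta$, move the base point to a point of that set. It is then enough to prove that for $x\in\mathcal T\cap Y_\delta$,
\begin{equation}\label{eq_ret}
\big|\{b\in[-1/\delta,1/\delta]^d:\ u(b)x\in\mathcal T\}\big|\ll\eps^{-C}\delta^{l+1/2-d}.
\end{equation}

Let $\mathfrak O\subseteq M_n(\R)$ be $M_n(\Z)$ in case (A), and the given order in case (B). It is an additive lattice that contains $\Gamma$, and $\Gamma\mathfrak O\Gamma=\mathfrak O$. Write $x=g_1\Gamma$ and $y_0=g_2\Gamma$. If $u(b)x=gy_0$ with $g$ as in the definition of $\mathcal T$, then
$$
Z=g^{-1}u(b)\in g_2\mathfrak Og_1^{-1}.
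$$
The matrix $Z$ determines $b$ up to $O(1)$, because $g$ is bounded. So it suffices to count the matrices $Z$ that occur.

Let $\Delta=\diag(1,\dots,1,\delta)=\delta^{1/n}z_{1/\delta}$. Then $\|Z\Delta\|\ll1$. Write $\zeta g^{-1}=\eta+O(\delta)$ with $\eta\in E$ bounded. Since $\eta u(b)=\eta$ and $\|u(b)\Delta\|\ll1$, we have
$$
\zeta Z\Delta=\eta+O(\delta).
$$
Split the range of $\eta$ into $O(\delta^{-l})$ cubes of side $\delta$. If $Z$ and $Z'$ belong to the same cube, then $(Z-Z')\Delta=O(1)$ and $\zeta(Z-Z')\Delta=O(\delta)$. Applying \eqref{eq_s} to the columns gives
$$
\|s_\zeta(Z-Z')z_{1/\delta}\|\ll1.
$$
Hence the number of $Z$ belonging to one cube is at most the number of points of norm $O(1)$ in the additive lattice
$$
\mathcal L=(s_\zeta g_2)\,\mathfrak O\,(z_{1/\delta}^{-1}g_1)^{-1}.
$$
This lattice depends only on the points $s_\zeta y_0$ and $z_{1/\delta}^{-1}x$ of $X$.

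In case (B) both points have bounded representatives, so the number is $O(1)$. The left side of \eqref{eq_ret} is then $\ll\delta^{-l}$. This suffices because $d\ge2l+1$.

In case (A), the point $z_{1/\delta}^{-1}x$ has a representative of norm $\ll\eps^{-C}$. Multiplying by it on the right, we are counting matrices whose $n$ columns lie in the lattice $s_\zeta y_0$ and have length $\ll\eps^{-C}$. There are $\ll\eps^{-C}\alpha(s_\zeta y_0)^n$ of them. Since $x\in\mathcal T\cap Y_\delta$, it follows from \eqref{eq_ss} and \eqref{eq_Y} that
$$
\alpha(s_\zeta y_0)^n\ll\delta^{-(2l-3/2)}.
$$
The left side of \eqref{eq_ret} is then $\ll\eps^{-C}\delta^{-3l+3/2}$. This suffices because $d\ge4l-1$.
\end{proof}

\subsection{Proof of Theorem \ref{th_erg}}
We may assume that $\int f\,d\mu=0$, that $\|f\|_{\Lip}\le1$, and that $D=D(\nu)$ is large. Put
$$
r=D^{\theta_1},\qquad\eps=r^{-\theta_2},\qquad\lambda_0=r^{\kappa_0/2n}.
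$$
The small positive numbers $\theta_1\le1/4$ and $\theta_2\le\kappa_0/4n$ will be chosen at the end. Implied constants may depend on them, but the exponents $C$ do not.

Let $\lambda$ run over the numbers $2^j\lambda_0\le r^2$, $j\ge0$. There are $O(\log r)$ of them. To each one attach
$$
\delta=\delta(\lambda)=\frac1{\eps\lambda},\qquad\text{so that}\quad r^{-2}\le\delta\le\lambda_0^{-1/2}.
$$

Fix a smooth function $\psi\ge0$ on $\R^d$, supported in the unit ball, with integral one. Let $\hat\nu$ be the image of $\nu$ under $z_r^{-1}$. It is the measure $\nu_{R/r,\,z_r^{-1}\Theta}$. Since $\nu$ is almost invariant under $u(rb)$ for $b\in\R^d$, $|b|\le1$, we have
\begin{equation}\label{eq_I}
\int f\,d\nu=\int I\,d\hat\nu+O(r/R),\qquad I(y)=\int_{\R^d}f(z_ru(b)y)\psi(b)\,db.
\end{equation}
Note that $|I|\le1$.

\smallskip\noindent\emph{Step 1: the exceptional set.}
Let $Y=X(\eps)\cap\bigcap_\lambda Y_{\delta(\lambda)}$. In case (B), $Y=X$.

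In case (A), $[z_{1/\delta}z_r]\le r^3\le D$. By (II), each of the conditions $y\in X(\eps)$ and $z_{1/\delta}^{-1}y\in X(\eps)$ fails on a set of $\hat\nu$-measure $\ll\eps^\sigma$.

Suppose that the second condition in \eqref{eq_Y} fails at $y$. By \eqref{eq_ss},
$$
\alpha(s_\eta y)\gg\delta^{-(2l-3/2)/n}
$$
for some $\eta$ in a fixed $\delta$-net of the unit sphere of $E$. The net has $O(\delta^{-(l-1)})$ elements. As $s_\eta$ commutes with $U$, the image of $\hat\nu$ under $s_\eta$ is $\nu_{R/r,\,s_\eta z_r^{-1}\Theta}$, and its parameter $D(\cdot)$ is at least $D/r^3$. By Proposition \ref{p_tail}, these $y$ have $\hat\nu$-measure
$$
\ll\delta^{-(l-1)}\big(\delta^{l-3/4}+(D/r^3)^{-\kappa_1}\big).
$$
Summing over $\lambda$, we get
\begin{equation}\label{eq_bad}
\hat\nu(X\setminus Y)\ll(\log r)\big(\eps^\sigma+\lambda_0^{-1/8}+r^{2l}(D/r^3)^{-\kappa_1}\big).
\end{equation}

\smallskip\noindent\emph{Step 2: integrals over affine planes.}
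For a row vector $c\in\R^{n-1}$ put $u^-(c)=\left(\begin{smallmatrix}I_{n-1}&0\\c&1\end{smallmatrix}\right)$. Partition $X(\eps)$ into $O(\eps^{-C})$ Borel sets $X_i$, with points $y_i\in X(\eps)$, so that every $y\in X_i$ can be written as
$$
y=gy_i,\qquad g=u^-(c)\,m(A)\,u(b_0),\qquad|c|,\ \|A-I_{n-1}\|,\ |b_0|\le\eps.
$$
Here $A\in\mathrm{GL}(n-1,\R)$, $b_0\in\R^{n-1}$, and $g$ is a Borel function of $y$.

For $b\in\R^d$ with $|b|\le1$, matrix multiplication gives
$$
u(b)g=u^-\!\Big(\frac c{1+cb}\Big)\,m\big((I_{n-1}+bc)A\big)\,u\big(b_0+A^{-1}\tilde b\big),\qquad\tilde b=\frac b{(1+cb)\det A}.
$$
The first two factors are within $O(\eps)$ of the identity, and they remain so after conjugation by $z_r$. The map $b\mapsto\tilde b$ preserves $\R^d$, and it is $O(\eps)$-close to the identity in the $C^1$ norm on the unit ball. Hence
$$
I(y)=\int_{\R^d}f\big(z_ru(b_0+A^{-1}b)y_i\big)\psi(b)\,db+O(\eps).
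$$

The function $t\mapsto f(z_ru(t)y_i)$ on $\R^{n-1}$ depends only on $i$. It is bounded by $1$ and is $O(r)$-Lipschitz. Multiply it by a fixed smooth cutoff that equals $1$ for $|t|\le2$ and $0$ for $|t|\ge3$. Then convolve it with $r^{2(n-1)}\phi(r^2t)$, where $\phi$ is a fixed Schwartz function with integral one and Fourier transform supported in the unit ball. The convolution changes values by $O(1/r)$. Call the result $F$. Then $\|F\|_2\ll1$, the transform $\hat F$ is supported in $|\xi|\le r^2$, and by (I),
\begin{equation}\label{eq_low}
|\hat F(\xi)|\ll\eps^{-C}r^{-\kappa_0}(1+|\xi|).
\end{equation}

Write $e(t)=e^{2\pi it}$, and let $\xi_{[d]}$ be the restriction of a row vector $\xi$ to $\R^d$. Fourier inversion gives
\begin{equation}\label{eq_four}
I(y)=\int_{\R^{n-1}}\hat F(\xi)\,e(\xi b_0)\,\hat\psi\big(-(\xi A^{-1})_{[d]}\big)\,d\xi+O(\eps).
\end{equation}
By \eqref{eq_low}, the range $|\xi|\le\lambda_0$ contributes $O(\eps^{-C}r^{-\kappa_0/2})$. The range $|(\xi A^{-1})_{[d]}|>1/\eps$ contributes $O(\eps)$, because $\hat\psi$ decays faster than any power and $r$ is a fixed power of $1/\eps$.

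\smallskip\noindent\emph{Step 3: plane waves.}
We estimate the shell $\lambda<|\xi|\le2\lambda$ by an $L^2$ argument of the kind used for projections by Falconer \cite{fa}. By the last remark, it is enough to integrate over those $\xi$ whose direction belongs to
$$
\Sigma(y)=\{\omega\in S^{n-2}:\ |(\omega A^{-1})_{[d]}|\le\delta\}.
$$
This set has measure $\ll\delta^d$. Define
$$
F_\omega(t)=\int_\lambda^{2\lambda}\hat F(s\omega)e(st)s^{n-2}\,ds,\qquad t\in\R.
$$
In polar coordinates, the remaining contribution of the shell to \eqref{eq_four} is
$$
J_\lambda(y)=\int_{\Sigma(y)}\int_{\R^d}F_\omega(\omega b_0+\omega A^{-1}b)\psi(b)\,db\,d\omega.
$$

By Plancherel's theorem, $\int\|F_\omega\|_2^2\,d\omega\ll\lambda^{n-2}$ and $\|F_\omega'\|_2\ll\lambda\|F_\omega\|_2$. For $\tau\in\delta\Z$, let $F^*(\omega,\tau)$ be the maximum of $|F_\omega|$ on $[\tau-2\delta,\tau+2\delta]$. Its square is at most the integral of $\delta^{-1}|F_\omega|^2+2|F_\omega F_\omega'|$ over this interval. Since $\delta^{-1}\le\lambda$, we obtain
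\begin{equation}\label{eq_max}
\int_{S^{n-2}}\sum_{\tau\in\delta\Z}F^*(\omega,\tau)^2\,d\omega\ll\lambda^{n-1}.
\end{equation}

Let $\omega\in\Sigma(y)$, and let $\tau\in\delta\Z$ be nearest to $\omega b_0$. Then $|\tau|\le1$, and the inner integral in $J_\lambda(y)$ is at most $F^*(\omega,\tau)$ in absolute value. The row vector $\zeta=(\omega,\tau)\in\R^n$ satisfies
$$
\zeta g^{-1}=(\omega A^{-1}-t_0c,\ t_0),\qquad t_0=(\tau-\omega b_0)\det A,\quad|t_0|\le\delta.
$$
So $\zeta g^{-1}$ is within $3\delta$ of $E$, and therefore $y\in\mathcal T_\delta(y_i,\zeta)$. By the Cauchy--Schwarz inequality,
$$
|J_\lambda(y)|^2\ll\delta^d\int_{S^{n-2}}\sum_{\tau\in\delta\Z,\ |\tau|\le1}F^*(\omega,\tau)^2\,1_{\mathcal T_\delta(y_i,(\omega,\tau))}(y)\,d\omega.
$$
The numbers $F^*(\omega,\tau)$ do not depend on $y\in X_i$. Lemma \ref{l_tube} applies to $\hat\nu$ because $R/r\ge r^2\ge1/\delta$. Together with \eqref{eq_max} and $n-1=d+l$, it gives
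\begin{equation}\label{eq_J}
\int_{X_i\cap Y}|J_\lambda|^2\,d\hat\nu\ll\eps^{-C}\delta^{d+l+1/2}\lambda^{n-1}\ll\eps^{-C}\lambda^{-1/2}.
\end{equation}

\smallskip\noindent\emph{Step 4: conclusion.}
Take square roots in \eqref{eq_J}, and sum over $i$ and $\lambda$. Combining this with \eqref{eq_I} and \eqref{eq_four}, we obtain
$$
\left|\int f\,d\nu\right|\ll\frac rR+\eps+\hat\nu(X\setminus Y)+\eps^{-C}\big(r^{-\kappa_0/2}+\lambda_0^{-1/4}\big).
$$
Choose $\theta_2$ so small that the last term is bounded by a negative power of $r$. Choose $\theta_1$ so small that $r^{2l}(D/r^3)^{-\kappa_1}\le1/r$. By \eqref{eq_bad}, every term is now bounded by a negative power of $D$. This proves Theorem \ref{th_erg}. \qed

\section*{Appendix}

\begin{proof}[Proof of Proposition \ref{p_tail}]
We use the system of inequalities of Eskin, Margulis and Mozes \cite{emm}; see also \cite{kklm}. Vectors fixed by $H$ obstruct the usual contraction. Benoist and Quint \cite{bq} overcame this by changing the height function. We use translates by the centralizer of $H$ instead.

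Put $s=n/2$, so that $0<s<k$. We may assume that $D=D(\nu)$ is large. Integrals with respect to $b$ are taken over $[0,1]^d$.

\smallskip\noindent\emph{A linear estimate.}
Let $v\in\bigwedge^i\R^k$ be a decomposable unit vector, $0<i<k$, written as in \eqref{eq_au}. If $\|v_1\|\le1/(10\sqrt d)$, then $\|a_Tu(b)v\|\gg T^i$. Otherwise
$$
\|a_Tu(b)v\|\gg T^i\big(|Pb-b_*|+T^{-k}\big)
$$
for some $b_*$ in the range of $P$, which has dimension $k-i$. In both cases, for $T\ge2$,
\begin{equation}\label{eq_lin}
\int\|a_Tu(b)v\|^{-s}\,db\ll T^{-is}\log T+T^{-(k-i)(k-s)}.
\end{equation}
The right side tends to $0$ as $T\to\infty$.

\smallskip\noindent\emph{Decomposable vectors in $\bigwedge^j\R^n$.}
Let
$$
M_0=4\cdot8^{1/s},\qquad g_*=\diag(M_0^{-k}I_l,M_0^lI_k),\qquad\theta=\frac1{M_0[g_*]}.
$$
The element $g_*$ commutes with $H$. For each $0<j<n$, one of $g_*^{\pm1}$ multiplies $w^0$ by a positive scalar at most $1/M_0$.

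Suppose that $\|w'\|<\theta\|w\|$. For that choice of sign, $\|g_*^{\pm1}w\|\le2\|w\|/M_0$. Also $\|a_Tu(b)w\|\ge\|w^0\|\ge\|w\|/2$. Hence $\|a_Tu(b)w\|^{-s}\le\frac18\|g_*^{\pm1}w\|^{-s}$.

If instead $\|w'\|\ge\theta\|w\|$, then \eqref{eq_lin} applies to some $v_I$ with $\|v_I\|\ge2^{-l}\theta\|w\|$. We can therefore fix $T\ge2$ such that $a=a_T$ satisfies, for all nonzero decomposable $w$ of degree $0<j<n$,
\begin{equation}\label{eq_w}
\int\|au(b)w\|^{-s}\,db\le\tfrac1{16}\|w\|^{-s}+\tfrac18\|g_*w\|^{-s}+\tfrac18\|g_*^{-1}w\|^{-s}.
\end{equation}

\smallskip\noindent\emph{Lattices.}
Write $\mathcal A\beta(y)=\int\beta(au(b)y)\,db$, and let $M_1=\max_b[au(b)]$. Let $0<j<n$, and let $w$ be a wedge of vectors of $y$ with $\|w\|=\alpha_j(y)^{-1}$.

If every other rational $j$-dimensional subspace of $y$ has covolume greater than $M_1^2\|w\|$, then $\alpha_j(au(b)y)=\|au(b)w\|^{-1}$ for all $b$, and \eqref{eq_w} applies.

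Otherwise there are two distinct such subspaces of covolume at most $M_1^2\|w\|$, one of them being the subspace of $w$. The product of the covolumes of their intersection and their sum is at most the product of their covolumes \cite[Lemma 5.6]{emm}. So for some $i\ge1$,
$$
\alpha_j(au(b)y)\le M_1\alpha_j(y)\le M_1^2\sqrt{\alpha_{j-i}(y)\alpha_{j+i}(y)}.
$$

Put
$$
\beta=\sum_{j=0}^n\vartheta^{j(n-j)}\alpha_j^s,\qquad\vartheta=\frac1{16nM_1^{2s}}.
$$
The mean of the values of $j(n-j)$ at $j-i$ and $j+i$ is $j(n-j)-i^2$. Hence $\vartheta^{j(n-j)}(\alpha_{j-i}\alpha_{j+i})^{s/2}\le\vartheta\beta$. Summing over $j$, we get
$$
\mathcal A\beta(y)\le\tfrac18\big(\beta(y)+\beta(g_*y)+\beta(g_*^{-1}y)\big)+2.
$$
Since $g_*$ commutes with $\mathcal A$, induction gives, for all $J\ge0$,
\begin{equation}\label{eq_iter}
\mathcal A^J\beta(y)\le2^{-J}\max_{|t|\le J}\beta(g_*^ty)+4.
\end{equation}

\smallskip\noindent\emph{Conclusion.}
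Let $J$ be the largest integer with $\max\{[g_*][a],T^{2k}\}^J\le D$, so that $J\asymp\log D$. Put $\eps_1=2^{-J/(ns)}$.

By (II), outside a set of $\nu$-measure $\ll J\eps_1^\sigma$, we have $g_*^ta^{-J}x\in X(\eps_1)$ for all $|t|\le J$. On $X(\eps_1)$, Minkowski's theorem gives $\beta\ll\eps_1^{-ns}=2^J$. So \eqref{eq_iter} shows that $\mathcal A^J\beta(a^{-J}x)\ll1$ outside that set.

On the other hand, $\mathcal A^J\beta(a^{-J}x)$ is the expectation of $\beta(u(b')x)$, where $b'\in\R^d$ is a random vector independent of $x$, with $|b'|\ll T^{kJ}\le D^{1/2}$. Since $R\ge D$, the law of $u(b')x$ differs from $\nu$ by $O(D^{-1/2})$ in total variation. As $\beta\gg\alpha^s$, Markov's inequality gives
$$
\nu\{\alpha\ge K\}\ll K^{-s}+J\eps_1^\sigma+D^{-1/2}.
$$
The last two terms are bounded by a negative power of $D$.
\end{proof}

\end{document}
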